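\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\renewcommand{\theequation}{\thesection.\alph{equation}}
\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}\newcommand{\GG}{\mathbf G}
\newcommand{\sF}{\mathscr F}\newcommand{\cE}{\mathcal E}
\newcommand{\cZ}{\mathcal Z}\newcommand{\cY}{\mathcal Y}
\newcommand{\fg}{\mathfrak g}\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}\newcommand{\fn}{\mathfrak n}
\newcommand{\fa}{\mathfrak a}
\newcommand{\Sh}{\mathrm{Sh}}\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Fr}{\mathrm{Fr}}\newcommand{\spe}{\operatorname{sp}}
\newcommand{\ad}{\mathrm{ad}}\newcommand{\Res}{\operatorname{Res}}

\title{Exceptional Shimura varieties and gerbes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
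\maketitle
\tableofcontents

\section{Introduction}

The zeta function of a Shimura variety can be compared with automorphic
$L$-functions once the points of its reduction are described in terms of the
underlying group. Langlands and Rapoport [LR, \S5] conjectured such a
description for every Shimura variety. All cases in which it has been proved,
even in a weakened form, come from families of abelian varieties. No such
family is available for the types $E_6$ and $E_7$ or for the mixed types $D$.
Our purpose is to prove the conjecture at almost all primes, with no
restriction on the type.

Let $(G,X_\infty)$ be a Shimura datum with reflex field $E$, and let $Z$ be the
centre of $G$. We assume throughout that
\begin{equation}\label{Z}
Z(\Q)\text{ is discrete in }Z(\A_f).
\end{equation}
This holds for all adjoint data and all data of Hodge type, and it places no
condition on the adjoint datum or on the derived group. To an admissible
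homomorphism of gerbes $\phi$ there are attached a reductive group $I_\phi$
over $\Q$, a set $X_p(\phi)$ with an operator $\Phi$, and a $G(\A_f^p)$-torsor
$X^p(\phi)$. If $G_{\rm der}$ is not simply connected, admissibility is meant
in the sense of [Ki] and [KSZ].

\begin{thm}\label{main}
Let $K\subset G(\A_f)$ be compact and open. For all but finitely many $p$ we
have $K=K_pK^p$ with $K_p$ hyperspecial, and the following holds at every prime
$\wp$ of $E$ above $p$. Let $S=\varprojlim_{K^p}S_{K_pK^p}$ be the smooth
canonical model over $O_\wp$. There is a bijection
\[
S(\overline{\mathbb F}_p)\;\cong\;\coprod_\phi\,
I_\phi(\Q)\backslash X_p(\phi)\times X^p(\phi),
\]
where $\phi$ runs over the equivalence classes of admissible homomorphisms. It
commutes with $G(\A_f^p)$ and carries the Frobenius to $\Phi$.
\end{thm}

The action of $I_\phi(\Q)$ is the natural one and is not twisted. By [LR, \S5]
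and [KSZ], the theorem implies Kottwitz's formula [LR, (1.1)] for the number of
points over finite fields.

In [LR, \S6] the conjecture is deduced, for PEL varieties of types $A$ and $C$,
from conjectures on algebraic cycles. The Hodge conjecture for CM abelian
varieties has now been proved [O]. With theorems of Milne [M2], [M3], this
makes the deduction unconditional; see [M4]. Certain quaternionic varieties
were treated by Reimann [R]. For abelian type, Kisin [Ki] proved the conjecture
up to a twist of the action of $I_\phi(\Q)$ by an element of
$I_\phi^{\ad}(\A_f)$. Kisin, Shin and Zhu [KSZ] controlled the twist well enough
to count points, and van Hoften [vH] treated parahoric levels.

For general data and large $p$, canonical models and special lifts of
$\mu$-ordinary points are due to Bakker, Shankar and Tsimerman [BST] and to
Madapusi and Youcis [MY]. Independence of $\ell$ for the Frobenius classes is
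proved in [KP], [HKKP] and [P]. We build on these works. In [MY] there is an
announcement of work by Lee and Madapusi on uniformization, special lifts and
point counting for these models. It should overlap with our \S3. We have not
seen it and do not use it.

The paper is arranged as follows. In \S2 we show that the admissible period
domain has no finite \'etale coverings. The proof is a dimension count,
suggested by the proof of connectedness by Gleason and Louren\c{c}o [GL]. In
\S3 we use this to divide $S(\overline{\mathbb F}_p)$ into isogeny classes
$\Delta\backslash X_p\times G(\A_f^p)$, each containing the reduction of a
special point. Automorphisms are produced from finiteness, and special points
from automorphisms, as in the work of Tate and in [Ki]. The central step is in
\S4, where $\Delta$ is identified with $I_\phi(\Q)$ as a group of adelic
elements. We extend scalars to a totally real field, so that the group is
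generated by subgroups of type $A_1$. This device comes from the work of
Piatetski-Shapiro, Borovoi and Milne on canonical models [M1]. The larger
Shimura variety may have bad reduction at $p$, so the argument takes place on
a small $p$-adic disc in its generic fibre. In \S5 we match isogeny classes
with admissible homomorphisms by counting special points.

The theorem falls short of the full conjecture in two respects. We assume
\eqref{Z}, and we exclude an unspecified finite set of primes. The primes are
excluded only to secure the properties (3.a)--(3.d) of the model, and the proof
applies at any hyperspecial prime where these hold. We also do not claim that
the bijection is canonical.

We write $k=\overline{\mathbb F}_p$ and $L=W(k)[1/p]$, and fix embeddings
$\overline\Q\subset\overline L\subset\mathbb C$ inducing $\wp$. A
\emph{classical} point is a point with values in $\overline L$. Hecke operators
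act on the left, $g[h,a]=[h,ag^{-1}]$. The cocharacter defining the Hodge
filtration of $h$ is $\mu_h$, and its class is $\mu$. The signs in the
conjecture are those of [KSZ], for which it is true for tori.

\section{The period domain}

In this section $G$ is an unramified group over $\Q_p$, $\mu$ is minuscule, and
$D$ is a $G$-isocrystal over $L$ whose class lies in $B(G,\mu)$. Let $J$ be its
group of automorphisms, the group of $\Q_p$-points of a connected reductive
group. Let $\Fl$ be the variety of filtrations of type $\mu$ on $D$, and $n$
its dimension.

The isocrystal defines a $G$-bundle $\mathcal B$ on the Fargues--Fontaine
curve. A geometric point $\xi$ of $\Fl$ defines a modification $\mathcal B_\xi$
at $\infty$, whose Kottwitz invariant is zero. The admissible locus $\Fl^a$
consists of the $\xi$ for which $\mathcal B_\xi$ is trivial, or equivalently
semistable. It is open and non-empty ([F], [SW]). We use Berkovich spaces, and
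$C,C',\dots$ denote complete algebraically closed extensions of $L$.

\begin{thm}\label{sc}
The space $\Fl^a_C$ is connected, and each of its finite \'etale coverings is
trivial.
\end{thm}

For an extension of valued fields let $d(C'/C)$ be the transcendence degree of
the residue extension plus the rational rank of the quotient of the value
groups. It is additive in towers and is at most $1$ for an extension generated
by one element. It is unchanged by completion, algebraic extension and tilting.
For a point $\xi$ over $C$ we put $d(\xi/C)=d(\mathscr H(\xi)/C)$.

Let $P$ be the Harder--Narasimhan reduction of $\mathcal B$. Its Lie algebra
$\fp$ is the part of slopes $\ge0$ of the adjoint bundle $\fg$. Choose a Borel
subgroup of the fibre $P_\infty$, and let $\A^n\subset\Fl$ be its open orbit.

\begin{lem}\label{codim}
If $\xi\in\A^n_C$ is not admissible, then $d(\xi/C)\le n-2$.
\end{lem}

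We first bound the field of definition of a parabolic reduction.

\begin{lem}\label{field}
Let $Q$ be a parabolic reduction of $\mathcal B$ over $C'\supset C$. Let $e$ be
the degree of the saturation of the image of $\fp$ in $\fg/\fq$. Then $Q$ is
defined over a subfield $C''$ with $d(C''/C)\le e$.
\end{lem}

\begin{proof}
Embed the variety of parabolic subgroups of the type of $Q$ equivariantly in a
projective space $\mathbb P(V)$. Then $Q$ is given by a nowhere vanishing
section $s$ of a bundle $\mathcal V=V_{\mathcal B}(-a)$ defined over $C$.
Generically $Q$ lies in one $P$-orbit. This orbit is defined over $\Q_p$,
because $\Q_p$ is algebraically closed in the function field. The equations of
its closure in some large degree give a homogeneous polynomial map of bundles
$q:\mathcal V\to\mathcal W$, defined over $C$, with $q(s)=0$. The kernel
$\mathcal K$ of $dq_s$ is the saturation of $\mathcal Os+\fp s$. It therefore
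has degree $e$ and slopes $\ge0$.

If $e>0$, choose a closed point of the curve over $C$, and a linear form on the
fibre of $\mathcal V$ there which is defined over $C$ and is non-zero on the
part of $\mathcal K$ of positive slopes. Its kernel in $\mathcal K$ has degree
$e-1$ and again has slopes $\ge0$. Repeating this at distinct points, we obtain
forms $\lambda_1,\dots,\lambda_e$ whose common kernel
$\mathcal K'\subset\mathcal K$ is a trivial bundle. Let $C''$ be the smallest
complete algebraically closed subfield containing $C$ over which the
$\lambda_i(s)$ are defined. Then $d(C''/C)\le e$.

Let $v$ be the difference of the two pull-backs of $s$ to
$C'^\flat\widehat\otimes_{C''^\flat}C'^\flat$. By descent it suffices to prove
$v=0$. The Berkovich spectrum $\mathcal M$ of this ring is connected. Realize
all its points $z$ in one large extension $\Omega$ of the first factor. Give
spaces of global sections the supremum norm over a fundamental annulus. Over
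$\Omega$, the continuous map of Banach spaces
$A=(dq_s,\lambda_1,\dots,\lambda_e)$ on $H^0(\mathcal V)$ has kernel
$H^0(\mathcal K')$, which is finite-dimensional over $\Q_p$. As
$H^1(\mathcal K')=0$, the image of $A$ is the kernel of the map to the sections
of the cokernel sheaf, so it is closed.

We have $q(s+v(z))=0$ and $\lambda_i(v(z))=0$, whence $|Av(z)|=O(|v(z)|^2)$. By
the open mapping theorem, $v(z)$ is within $O(|v(z)|^2)$ of $H^0(\mathcal K')$.
Every small value of $|v(z)|$ is thus the norm of an element of
$H^0(\mathcal K')$, and there are only countably many such norms. But
$z\mapsto|v(z)|$ is continuous on $\mathcal M$ and vanishes at the diagonal.
Hence it is zero.
\end{proof}

\begin{proof}[Proof of Lemma \ref{codim}]
We may take $G$ adjoint. Parabolic reductions of $\mathcal B$ and of
$\mathcal B_\xi$ are the same, being determined at the generic point. Write
$\deg$ for degrees computed in $\mathcal B$ and $\deg'$ for those computed in
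$\mathcal B_\xi$. For a reduction $Q$ to a maximal parabolic subgroup over
$\Q_p$, let $\omega_Q$ be the sum of the corresponding Galois orbit of
fundamental weights. The number $a(Q)=\deg'\omega_Q$ is an integer, since the
Kottwitz invariant vanishes. As $\mathcal B_\xi$ is unstable, some $Q$ has
$a(Q)\ge1$. Let $\fa$ be the saturated subbundle with generic fibre
$\fn_P\cap\fn_Q$, the intersection of the nilradicals. Among all $Q$ with
$a(Q)\ge1$, choose one for which the rank $r(Q)$ of $\fn_Q/\fa$ is least.

Suppose $r(Q)=0$. Then $Q\supset P$. Since $a(Q)$ depends only on the
$Q_\infty$-orbit of $\xi$, no point of $\A^n$ is admissible. This is absurd, so
$r(Q)>0$. We claim that
\begin{equation}\label{two}
\deg'(\fn_Q/\fa)\ge2 .
\end{equation}
Put $Q'=(P\cap Q)N_Q$. At the geometric generic point choose a maximal torus in
$P\cap Q$ and a Borel subgroup of $Q'$ containing it. Let $M_Q$ be the Levi
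factor of $Q$. Its positive roots are roots of $P$. Let $R$ be the set of roots
in $N_Q$ and not in $N_P$. It is also the set of roots in $N_{Q'}$ and not in
$N_P$. It contains a simple root $\alpha$, for otherwise $P$ would be standard
and contained in $Q$. If $Q_i\ne Q$ is another maximal reduction containing
$Q'$, then $\alpha$ is not in $N_{Q_i}$, so $r(Q_i)<r(Q)$. Hence $a(Q_i)\le0$.

The sum of the roots in $R$ is a rational character of $Q'$, say
$\lambda=m\omega_Q-\sum m_i\omega_{Q_i}$. For a simple root $\beta$ of $M_Q$
the space $\fn_P\cap\fn_Q$ is stable under the root group of $\beta$. So the
sum of its roots is $\ge0$ on $\beta^\vee$, and this gives $m_i\ge0$. The
positive roots are the disjoint union of $R$, the positive roots of the Levi
factor of $Q'$, and the positive roots in $N_P$. The sum of the second set is
$\le0$ on $\alpha^\vee$. So is the sum of the third, because $-\alpha$ is a
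root of $P$. Thus $m=\langle\lambda,\alpha^\vee\rangle\ge2$. Finally, filter
$\fn_Q$ by its central series. The saturations of the graded pieces of $\fa$
are associated to $Q'$-stable subspaces, so
$\deg'(\fn_Q/\fa)\ge\deg'\lambda$. This proves \eqref{two}.

Let $c$ be the codimension of the $Q_\infty$-orbit of $\xi$. It is the number
of root spaces of $\fn_Q$ that acquire a pole under the modification. Hence
$\deg'(\fn_Q/\fa)\le\deg(\fn_Q/\fa)+c$. Since $\fa$ is the orthogonal
complement of $\fp+\fq$, the number in Lemma \ref{field} is
$e=-\deg(\fn_Q/\fa)$. The orbit is defined over $C''$, so
\[
d(\xi/C)\le e+(n-c)\le n-\deg'(\fn_Q/\fa)\le n-2. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{sc}]
The complement of $U=\A^n_C\cap\Fl^a_C$ in the smooth space $\Fl^a_C$ is Zariski
closed and nowhere dense. It therefore suffices to treat $U$. Let $U'\to U$ be
finite \'etale, fix $x\in U(C)$, and let $x'$ lie above $x$. For $y\in U$ and
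$v\in\A^n$ consider the curve
\[
c_{y,v}(t)=(1-t)x+ty+t(1-t)v .
\]
Let $\beta(y)\in U\times\A^n$ be the Gauss point of the fibre over $y$, and let
$C'$ be a field containing $\mathscr H(y)$. Take $(y,v)=\beta(y)$. If
$z=c_{y,v}(t)$ with $t\ne0,1$, then $v$ is a rational function of $z$ and $t$
over $C'$, so $d(z/C')\ge n-1$. By Lemma \ref{codim}, applied over $C'$, the
whole affine line maps into $U$.

In characteristic zero the analytic affine line has no geometric finite \'etale
coverings [L\"u]. So the curve has a unique lift to $U'$ starting at $x'$, and
the lift is defined over $\mathscr H(\beta(y))$. Over the compact disc
$|t|\le1$ the lift extends to all parameters near $\beta(y)$ [B, \S4.3].
Evaluate at $t=1$. Since $\beta$ is continuous, we obtain a continuous section
of $U'\to U$. It induces trivial extensions of residue fields, because
$\mathscr H(y)$ is algebraically closed in $\mathscr H(\beta(y))$. So it is
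analytic. As $x'$ varies these sections identify $U'$ with $U\times U'_x$.
Taking for $U'$ an open and closed subset shows that $U$ is connected.
\end{proof}

We close with a known lemma. Call a cocharacter of a maximal torus of $J$
\emph{adapted} if it lies in the class $\mu$ and its Galois average is the
Newton cocharacter of $D$.

\begin{lem}\label{fix}
Every maximal torus $T$ of $J$ has an adapted cocharacter. The filtration
defined by an adapted cocharacter is a classical point of $\Fl^a$ fixed by $T$.
\end{lem}

\begin{proof}
The first assertion is [KMS, Cor.~1.1.17]; compare [LR, Lemma 5.11]. In any
representation, the Harder--Narasimhan filtration of the resulting filtered
isocrystal is $T$-stable. On a $T$-stable subisocrystal the Hodge and Newton
degrees agree, because its determinant is a rational character of $T$. So the
filtration is weakly admissible, hence admissible.
\end{proof}

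\section{Isogeny classes}

We return to the Shimura datum and shrink $K$ so that it is neat. For almost
all $p$ there are models with the following properties.

\begin{itemize}
\item[(3.a)] The $S_{K_pK^p}$ are smooth over $O_\wp$, and proper if $\Sh_K$ is.
The transition maps are finite \'etale, and $G(\A_f^p)$ acts on the limit $S$.

\item[(3.b)] A point of $\Sh_K$ over a finite extension of $L$ extends to $S_K$
if and only if its $p$-adic Galois representation is potentially crystalline.
On this locus the $K_p$-local system is crystalline. It comes from a shtuka on
$S_K$, with an associated $F$-crystal $\cE$ on the special fibre, and all this
is Hecke equivariant. For $k'\supset k$ algebraically closed and $x\in S(k')$,
the completion of $S_{W(k')}$ at $x$, with its shtuka, is isomorphic to the
completion at the base point of the integral local Shimura variety of $\cE_x$.
On generic fibres this isomorphism is given by the period map. The
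$\mu$-ordinary locus is dense.

\item[(3.c)] At points over sufficiently large finite fields, the characteristic
polynomial of Frobenius in a representation of $G$ is rational. It is the same
for all $\ell\ne p$ and for $\cE$.

\item[(3.d)] $S_K$ has a smooth compactification whose boundary has relative
normal crossings and whose generic fibre is a toroidal compactification.
\end{itemize}

Properties (3.a) and (3.b) hold for the limpid canonical models of [MY]. These
are formally \'etale over the stack of apertures, and the assertion about
completions is then the local representability theorem of [I, \S5], whose proof
applies over any algebraically closed base field. Property (3.c) is
[P, Thm.~1.1 and Cor.~1.2], and (3.d) follows by spreading out.

By Abhyankar's lemma, (3.d) has two consequences. First, along a curve in the
special fibre that meets the boundary, the local $\ell$-adic monodromy contains
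a non-trivial unipotent element. Second, the geometric monodromy of the special
fibre is Zariski dense in $G_{\rm der}$. The adjoint local system is then pure
of weight zero [La]. The local systems attached to $G_{\rm ab}$ are sums of pure
ones by the reciprocity law. Hence the local system of any representation is a
direct sum of pure ones, and by (3.c) so is its $F$-isocrystal.

Fix $D$ as in \S2. Let $M_\infty\to\Fl^a$ be the $G(\Q_p)$-torsor of
trivializations of $\mathcal B_\xi$, and $M=K_p\backslash M_\infty$. Let $X_p$ be
the affine Deligne--Lusztig variety and $\spe:M\to X_p$ the specialization map
([SW], [PR]). The tube of a point of $X_p(k)$ is an open polydisc over $L$ [I].
Put $\GG=J\times G(\A_f^p)$.

Let $Y(k')$ be the set of pairs $(x,\iota)$ with $x\in S(k')$ and $\iota$ an
isomorphism of $\cE_x[1/p]$ with $D$. The group $\GG$ acts on $Y$. The lattice
$\iota(\cE_x)$ defines a map $Y\to X_p$, whose fibre in $Y(k)$ over $m$ we call
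$Y_m$. Let $\Sh$ be the Shimura variety at infinite level. Define a
$\GG$-equivariant \'etale sheaf on $\Fl^a$ by
\[
\sF(U)=\{G(\Q_p)\text{-equivariant maps }
U\times_{\Fl^a}M_\infty\to\Sh\text{ over }L\}.
\]

\begin{lem}\label{stalk}
On the tube of $m\in X_p(k)$ the sheaf $\sF$ is constant with value $Y_m$. A
section over a connected space is determined by its value at one classical
point.
\end{lem}

\begin{proof}
By (3.b) every $y\in Y_m$ gives a section $\sigma_y$ over the tube. Let $\sigma$
be a germ at a classical point $v$ of the tube. Its value is a point
$\tilde x$ of the Shimura variety with an isomorphism between the Galois
representations at $\tilde x$ and at $v$. So $\tilde x$ has a reduction $x$, and
the isomorphism gives a pair $y=(x,\iota)$. The point of $M$ corresponding to
$\tilde x$ under $\sigma_y$ has the same period and the same lattice as $v$, so
it is $v$. Near $v$ we can thus write $\sigma=\sigma_y\circ u$, where $u$
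preserves the local system and is the identity on its fibre at $v$. Then $u$
preserves the associated filtered bundle with connection, hence the period map,
and so $u=1$. The rest is the identity theorem.
\end{proof}

A \emph{special pair} $s=(T,h)$ consists of a maximal torus $T\subset G$ and an
$h\in X_\infty$ that factors through $T$. The point $[h,1]$ has a potentially
crystalline Galois representation with values in $T(\Q_p)$. It defines an
isocrystal $D_s$, an embedding $T(\A_f)\subset\GG$, the point $\xi_s\in\Fl^a$
given by the adapted cocharacter $\mu_h$, and a germ $\sigma_s$ at $\xi_s$. The
group $T(\Q)$ fixes $[h,1]$, and therefore fixes $\sigma_s$.

By an \emph{isomorphism} between objects attached to $D$ and $D'$ we shall mean
one induced by an isomorphism $D\to D'$ and an element of $G(\A_f^p)$.

\begin{lem}\label{special}
Suppose $\delta=(\delta_p,\delta^p)\in\GG$ fixes a classical point $\xi$ and a
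germ $\sigma$ at $\xi$.
\begin{itemize}
\item[(a)] There is $\varepsilon\in G(\Q)$ which is conjugate to $\delta^p$ in
$G(\A_f^p)$ and to $\delta_p$ over $\overline L$.
\item[(b)] If the centralizer of $\varepsilon$ is a maximal torus $T$, then
$(\sigma,\delta)$ is isomorphic to $(\sigma_s,\varepsilon)$ for a special pair
$s=(T,h)$.
\end{itemize}
\end{lem}

\begin{proof}
Take $\tilde m\in M_\infty$ above $\xi$ and write
$\delta_p\tilde m=g_p^{-1}\tilde m$. By the comparison isomorphism $g_p$ is
geometrically conjugate to $\delta_p$. The element $g=(g_p,\delta^p)$ fixes
$\sigma(\tilde m)=[h,a]$. By \eqref{Z} we have
$\Sh(\mathbb C)=G(\Q)\backslash X_\infty\times G(\A_f)$. So
$\varepsilon=aga^{-1}$ is rational and commutes with $h$. In case (b), $h$
factors through $T$. We can arrange $a=1$ by moving $\tilde m$ and applying an
element of $G(\A_f^p)$, and we conclude by Lemma \ref{stalk}.
\end{proof}

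\begin{thm}\label{unif}
Every germ of $\sF$ at a classical point extends to a unique global section.
Every global section is isomorphic to the extension $\Theta_s$ of some
$\sigma_s$.
\end{thm}

The proof needs three lemmas. Call $\delta\in\GG$, or $\delta^p$,
\emph{hyperbolic} if for some $\ell\neq p$ the component $\delta_\ell$ lies in a
split maximal torus of $G_{\Q_\ell}$ and no root takes a unit value on it. That
torus is then the centralizer of every non-zero power of $\delta_\ell$.

\begin{lem}\label{hyp}
Every $y\in Y(k)$ is fixed by a hyperbolic $\delta$.
\end{lem}

\begin{proof}
Let $y=(x,\iota)$. For a suitable $q$ we have $\Fr_qx=\gamma x$ with
$\gamma\in K^p$. By (3.c) there is an $\ell$ for which $G_{\Q_\ell}$ is split and
the eigenvalues of $\gamma_\ell$ lie in $\Q_\ell$. After replacing $q$ by a
power, $\gamma_\ell$ lies in a Borel subgroup. Choose a hyperbolic
$a\in G(\Q_\ell)$ in this subgroup which contracts its unipotent radical. After
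replacing $q$ by a further power, $a^i\gamma a^{-i}\in K^p$ for all $i\ge0$.

The points $a^ix$ then lie in the compact set above $S_K(\mathbb F_q)$. So
$a^{i'}x=\kappa a^ix$ for some $i'>i$ and some $\kappa\in K^p$ as small as we
please. By the Iwahori factorization, $\kappa_\ell^{-1}a^{i'-i}$ is conjugate to
the product of $a^{i'-i}$ with a compact element of the torus. Thus $a^ix$, and
hence $x$, is fixed by a hyperbolic element $\delta^p$. Let $\delta_p$ be the
induced automorphism of $\cE_x$, transported by $\iota$.
\end{proof}

\begin{lem}\label{scheme}
Let $\delta$ be hyperbolic. Its fixed points in $Y$ are the points of a scheme
$Y^\delta$, locally of finite type over $k$.
\begin{itemize}
\item[(a)] The image of $Y^\delta$ in $X_p$ is bounded modulo the centralizer
$J_\delta$ of $\delta_p$.
\item[(b)] Let $X'\subset X_p$ be closed and bounded, and let $J'\ni\delta_p$ be
a compact open subgroup acting trivially on $X'$. Over $X'$ the perfection of
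$Y^\delta$ is \'etale locally constant. The centralizer $K_\delta$ of $\delta$
in $J'\times K^p$ acts freely on its fibres, with finitely many orbits.
\end{itemize}
\end{lem}

\begin{proof}
Put $K'=K^p\cap(\delta^p)^{-1}K^p\delta^p$. On the locus in $S_k$ where $x$ and
$\delta^px$ have the same image in $S_K$, write $\delta^px=\kappa(x)x$. The
quotient of this locus by $K'$ is noetherian, so the twisted $K'$-conjugacy
class of $\kappa(x)$ is locally constant on it. Hence the reduced fixed locus of
$\delta^p$ is a torsor, under the centralizer $K^p_\delta$ of $\delta^p$ in
$K^p$, over a closed subvariety $\cZ\subset S_{K_pK'}\otimes k$. The $\ell$-adic
monodromy of $\cZ$ lies in a torus. So no curve in $\cZ$ meets the boundary, and
$\cZ$ is proper.

An abelian local system on a normal variety over a finite field has finite
geometric monodromy [De2, 1.3.4]. We can therefore find a smooth projective
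$\cZ'$, mapping onto $\cZ$, on which the $\ell$-adic local system is
geometrically constant. Fix a faithful representation. By (3.c) and Chebotarev's
theorem (see [A] for isocrystals), the other local systems and the
$F$-isocrystal have geometrically constant semisimplifications on $\cZ'$. Being
sums of pure objects they are geometrically semisimple ([De2], [AC]), and so
they are constant. \'Etale sheaves and morphisms of convergent isocrystals
descend along proper surjections [Og]. Hence the torsor and $\cE[1/p]$ are
\'etale locally constant on $\cZ$.

Consider the sheaf on $\cZ$ of pairs consisting of a section of the torsor and
an isomorphism $\cE[1/p]\cong D$ carrying the action of $\delta^p$ to
$\delta_p$. Over a union of components it is an \'etale torsor under the
discrete group $J_\delta\times K^p_\delta$, and elsewhere it is empty. Its
\'etale space is $Y^\delta$. Since $\cZ$ is quasi-compact, (a) follows.

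As $J$ acts properly on $X_p$, the part $\overline Y$ of
$K_\delta\backslash Y^\delta$ above $X'$ is quasi-compact, and hence proper. Let
$y\in Y^\delta(k)$ lie above $m\in X'$. Let $O\supset k$ be a complete valuation
ring of rank one with residue field $k$ and algebraically closed fraction field.
By (3.b), an $O$-point of $X'$ centred at $m$ comes from exactly one $O$-point
of $S$, with a trivialization of its isocrystal, centred at $y$. By uniqueness
that point is fixed by $\delta$. So $\overline Y\to X'$ lifts such $O$-points
uniquely. It is therefore finite, and over the strict henselization at $m$ each
of its local pieces is bijective on geometric points. After perfection it is
finite \'etale, which proves (b).
\end{proof}

\begin{lem}\label{cover}
Let $V\subset M$ be a quasi-compact rigid open subspace, with image $U$ in
$\Fl^a$. There is a compact open subgroup $J_V\subset J$, acting trivially on
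$\spe(V)$, with the following property. For each hyperbolic $\delta$ with
$\delta_p\in J_V$ there is an \'etale locally constant subsheaf
$\sF^\delta\subset\sF|_U$ whose stalk at a classical $v\in V$ is
$Y^\delta_{\spe v}$. The group $K_\delta$, formed with $J'=J_V$, acts on
$\sF^\delta$ over $U$ and induces the given action on these stalks.
\end{lem}

\begin{proof}
Let $\mathcal J$ be a subgroup of $G_L^{\rm an}$ which is a small closed polydisc
about $1$. Its action on $\Fl$ lifts to $V$. The tube of the diagonal of
$X_p\times X_p$ is open and $V$ is compact, so after shrinking $\mathcal J$ we
have $\spe(jv)=\spe(v)$ identically. Put $J_V=J\cap\mathcal J(L)$, and let $X'$
be the closure of $\spe(V)$.

Let $v\in V$ be classical, with image $\xi$. The pull-back of $\sF$ along the
orbit map $\mathcal J\to\Fl^a$ of $\xi$ is constant by Lemma \ref{stalk}. The
action of $j\in J_V$ on $\sF_\xi=Y_{\spe v}$ is the map $\sF_\xi\to\sF_{j\xi}$
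followed by transport along $\mathcal J$. So it depends only on $\xi$. A
subsheaf on $V$ with the stated stalks and action will therefore descend to
$U$, and it suffices to construct one on $V$.

Lift the \'etale $\cZ$-scheme $Y^\delta$ to the completion of $S_{K_pK'}$ along
$\cZ$, and let $\cY$ be the generic fibre. It has no boundary, since $\cZ$ is
proper and $Y^\delta$ is locally constant over $\cZ$. On $\cY$ the isocrystal and
the prime-to-$p$ tower are trivialized. This gives a period map $\cY\to M$ and a
section of $\sF$ over $\cY$. By (3.b), used over all $k'$, the map $\cY\to M$ is
\'etale, and its fibre over any geometric point $v$ is the fibre of $Y^\delta$
over $\spe v$. Thus $\cY$ is a subsheaf of $\sF|_M$ with the right stalks.

Discard the components of $V$ over which $\cY$ is empty. Then finitely many
affinoids $V'\subset\cY\times_MV$ cover $V$. We may choose them so that their
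reductions $\widetilde V'$ map to $Y^\delta$, and thereby to $X'$. By Lemma
\ref{scheme}(b), after an \'etale refinement $Y^\delta\times_{X_p}\widetilde V'$
is a disjoint union of copies of $\widetilde V'$, up to perfection. The inverse
image of each copy in $\cY\times_MV'$ is open and closed. It is \'etale over $V'$
without boundary and has one point in each geometric fibre, so it is isomorphic
to $V'$. Hence $\cY|_V$ is locally constant, and $K_\delta$ acts on it by
permuting the copies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{unif}]
Let the germ correspond to $y\in Y_m$, with $m=\spe v$. Let $\delta$ be a
hyperbolic element fixing $y$. The element $\delta_p$ is compact, and we are
free to replace $\delta$ by a power.

We first show that $\delta_p$ is semisimple. Let $\delta_p=\tau u$ be its Jordan
decomposition. By Jacobson--Morozov there is $j\in J$ commuting with $\tau$ such
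that $j^{-1}uj=u^{p^2}$. Choose $V$ containing $v$ and $jv$ with connected image
$U$. After passing to a power, all the $\delta_i=j^{-i}\delta j^i$, $i\ge0$,
have $p$-component in $J_V$. If $Y_m^{\delta_i}$ is non-empty, so is
$Y_{jm}^{\delta_i}$ by Lemma \ref{cover}, and hence so is
$Y_m^{\delta_{i+1}}$. By induction all the points $j^im$ lie in the image of
$Y^\delta$. By Lemma \ref{scheme}(a) the $j^i$ are bounded modulo $J_\delta$.
So the limit $\tau$ of $j^{-i}\delta_pj^i$ is conjugate to $\delta_p$, as
claimed.

By Lemma \ref{fix}, $\delta_p$ fixes a classical point $\xi_0$. The sheaves
$\sF^{\delta^N}$, for varying $U$ and sufficiently divisible $N$, have as their
union a subsheaf $\sF'\subset\sF$ on all of $\Fl^a$. It contains the given germ.
Its stalk $A$ at $\xi_0$ is non-empty by connectedness. A sufficiently small
element of $J$ that fixes $\xi_0$ also fixes a given point of $M$ above it. Its
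natural action on $\sF_{\xi_0}$ is then the action of Lemma \ref{cover}. In
particular each $\sigma\in A$ is fixed by a power of $\delta$.

Lemma \ref{special}(b) attaches to $\sigma$ a torus $T$ over $\Q$. The group
$T(\A_f)\subset\GG$ is the centralizer of that power of $\delta$, the power lies
in $T(\Q)$, and $T(\Q)$ fixes $\sigma$. For two germs the tori are the
centralizers of two geometrically conjugate rational elements, so the
isomorphism between them is defined over $\Q$. Thus $T(\Q)\subset\GG$ does not
depend on $\sigma$, and it acts trivially on $A$. Consequently one power of
$\delta$ fixes all of $A$. On a connected quasi-compact $U\ni\xi_0$ we therefore
have $\sF'=\sF^{\delta^N}$ for suitable $N$.

The monodromy of $\sF'|_U$ on $A$ commutes with $T(\A_f^p)$, with $T(\Q)$, and
with an open subgroup of $T(\Q_p)$ depending on $U$. So it commutes with the
closure of $T(\Q)T(\A_f^p)$. This closure does not depend on $U$, and it is open
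because $T$ is a quotient of an induced torus. Let $K_T$ be a compact open
subgroup of it. The finite sets $K_T\backslash A$ define finite \'etale
coverings of the various $U$, and these glue to a covering of $\Fl^a$. It is
geometrically trivial by Theorem \ref{sc}. It is trivial over $L$, since it
splits over a tube, and a tube has an $L$-point. By Lemma \ref{scheme}(b), $A$
injects into $\varprojlim K_T\backslash A$. So $\sF'$ is constant. The given
germ extends, and the extension passes through a germ in $A$, which is
isomorphic to some $\sigma_s$.
\end{proof}

The theorem and Lemma \ref{stalk} give
\[
Y(k)=\Gamma(\Fl^a,\sF)\times X_p(k).
\]
We write $\overline\Theta(m)\in S(k)$ for the point underlying $(\Theta,m)$, and
$\Delta_\Theta\subset\GG$ for the stabilizer of $\Theta$. An \emph{isogeny class}
is an isomorphism class of pairs $(D,\Theta)$. Now $J\backslash Y(k)$ is the set
of points of $S(k)$ with isocrystal $D$. Hence
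$(m,g)\mapsto g^{-1}\overline\Theta(m)$ defines a $G(\A_f^p)$-equivariant
bijection
\begin{equation}\tag{3.e}\label{dec}
\coprod_{(D,\Theta)/\cong}\Delta_\Theta\backslash X_p(k)\times G(\A_f^p)
\;\xrightarrow{\ \sim\ }\;S(k).
\end{equation}
Let $r=[E_\wp:\Q_p]$. Let $\Fr$ be the $p^r$-Frobenius, and $\Phi$ the operator
on $X_p(k)$ given by the $r$-th power of the Frobenius $\varphi$ of $D$.

\begin{thm}\label{frob}
We have $\Fr\,\overline\Theta(m)=\overline\Theta(\Phi m)$.
\end{thm}

\begin{proof}
We argue by density of the ordinary locus, as is usual for the congruence
relation. Let $t\in G(\Q_p)$. Call $x\in S(k)$ \emph{$t$-good} if it has a
classical lift $\tilde x\in\Sh$ such that $t\tilde x$ reduces to $\Fr x$, and
the isomorphism $\cE_{\Fr x}[1/p]\to\cE_x[1/p]$ induced by $t$ is $\varphi^r$.
Suppose $x=\overline\Theta(m)$ is $t$-good, and write
$\tilde x=\Theta(\tilde m)$ with $\spe\tilde m=m$. Then
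$\spe(t\tilde m)=\Phi m$ and $\Theta(t\tilde m)=t\tilde x$, which gives the
formula. It remains to find a $t$ for which all points are good.

Let $D$ be $\mu$-ordinary. Then $J$ fixes a classical point of $\Fl^a$, the
period of the canonical lift. Choose $\tilde m_0\in M_\infty$ above it. Each
$\Delta_\Theta$ contains a hyperbolic element, so by Lemma \ref{special} each
$\Theta(\tilde m_0)$ is a special point, with a pair $(T,h)$. The reductions of
these points exhaust the ordinary locus, since all ordinary crystals are
isomorphic [W].

Order the roots of $T$ so that the Newton cocharacter $\nu$ is dominant. Each
conjugate of $\mu_h$ over $\Q_p$ is at most the dominant member of its class.
The conjugates have average $\nu$, and so do these dominant members, because $D$
is ordinary. Hence all the conjugates are dominant, and $\mu_h$ is defined over
$E_\wp$.

Fix a lift $w$ of $\Fr$ to the Weil group of $E_\wp$. By the reciprocity law,
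$w\Theta(\tilde m_0)=t\,\Theta(\tilde m_0)$, where $t^{\pm1}$ is the value at a
fixed uniformizer of the reflex norm
$\Res_{E_\wp/\Q_p}\mathbb G_m\to G_{\Q_p}$. The reflex norm is determined by the
representation of inertia at $\tilde m_0$, so $t$ does not depend on $\Theta$.
The isomorphism given by $t$ between the CM motives of the two points respects
the level structures away from $p$. Its reduction is thus the Frobenius, as in
the theorem of Shimura and Taniyama. So every ordinary point is $t$-good.

Let $H_K$ be the normalization of $S_K\times S_K$ in the Hecke correspondence of
$t$. By [PR, Thm.~2.7.7], a homomorphism of shtukas on the generic fibre of a
normal flat scheme extends uniquely to the scheme. So $t$ gives an isomorphism
between the two pull-backs of $\cE[1/p]$ to the perfected special fibre of
$H_K$. The points where the second projection is $\Fr$ of the first, and where
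this isomorphism is $\varphi^r$, form a closed subset. It is finite over
$S_K\otimes k$ and its image contains the ordinary locus, so it is surjective.
Pass to the limit over $K^p$, the fibres being finite and non-empty. Every point
of the limit lifts to characteristic zero, because $H_K$ is flat and the
transition maps are \'etale. Thus every point of $S(k)$ is $t$-good.
\end{proof}

\section{The motivic Galois group and the groups $\Delta$}

Let $\mathrm{Mot}$ be the category of motives generated by abelian varieties
over $k$. The Hodge conjecture holds for CM abelian varieties [O]. It implies
the Tate conjecture and the standard conjecture of Hodge type for abelian
varieties over $k$ ([M2], [M3]). These are the hypotheses used in
[LR, Thm.~4.4]; see [M4, 3.13]. That theorem identifies the gerbe of
$\mathrm{Mot}$ with the pseudomotivic gerbe $\mathscr P$. The identification
respects the local structures, and it carries the reduction of CM motives to
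the homomorphism $\psi_\mu$ for the Serre group.

Under \eqref{Z} all special pairs satisfy the Serre condition, and admissible
homomorphisms factor through $\mathscr P$. We may thus view an admissible $\phi$
as a tensor functor $\operatorname{Rep}G\to\mathrm{Mot}$. Then $I_\phi$ is its
automorphism group, $X_p(\phi)$ is the set $X_p(k)$ of its crystalline
realization, and $X^p(\phi)$ is the set of trivializations of its adelic
realization. (The identification is ambiguous by an adelic point of the kernel
of the gerbe. Such a point is central in $I_\phi(\A_f)$ and does not affect the
quotient in Theorem \ref{main}.)

For a special pair $s=(T,h)$, the homomorphism $\phi_s=\psi_{T,\mu_h}$ is the
reduction of the CM motives at $[h,1]$. Its crystalline realization is $D_s$,
and its adelic realization is trivialized. Put $I_s=I_{\phi_s}$. Then
\[
T(\Q)\subset I_s(\Q)\subset I_s(\A_f)\subset\GG .
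\]
The group $I_s(\A_f)$ is the centralizer of the Frobenius $\pi\in T(\Q)$ over
any sufficiently large finite field. Write $\Delta_s$ for the stabilizer of
$\Theta_s$.

\begin{thm}\label{aut}
The subgroups $\Delta_s$ and $I_s(\Q)$ of $\GG$ are equal.
\end{thm}

We need a local substitute for $\Theta_s$. Let $s$ be a special point of any
Shimura datum satisfying \eqref{Z}, with no hypothesis at $p$. The objects
$D_s$, $J$, $\GG$, $\Fl$ and $I_s$ are still defined. Let $\Sigma$ be a finite
set of primes different from $p$, and let $K$ be a neat product subgroup with
$K_\ell$ pro-$\ell$ for $\ell\in\Sigma$.

The $p$-adic local system on $\Sh_K$ is de Rham [LZ], and the associated
filtered bundle with connection is the standard one [DLLZ]. On a small polydisc
$B$ about $s$ the connection trivializes this bundle. The period map $B\to\Fl$
is then an open immersion, because the Kodaira--Spencer map is an isomorphism.
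A polydisc has no geometric coverings with group of order prime to $p$. So $B$
lifts uniquely, through $s$, to the variety $\Sh_{K^\Sigma}$ of infinite level
at $\Sigma$.

Call $(j,g)\in J\times G(\Q_\Sigma)$ a \emph{motion} of $B$ if $g$ maps
$B\subset\Sh_{K^\Sigma}$ onto itself and acts by $j$ on horizontal sections. The
motions form a group. By the identity theorem we have the following criterion.
\begin{itemize}
\item[(4.a)] Suppose that $j$ preserves the image of $B$ in $\Fl$, that
$gs\in B$, and that the map induced by $g$ between the de Rham fibres at $s$ and
$gs$ is $j$. Then $(j,g)$ is a motion.
\end{itemize}
We say that a subgroup $\Gamma\subset\GG$ \emph{acts near $s$} if, for all
$\Sigma$, $K$ and small $B$, the pair $(\gamma_p,\gamma_\Sigma)$ is a motion for
every $\gamma\in\Gamma$ whose component outside $\Sigma$ is close enough to $1$.

By (4.a) this property passes to the image of $\Gamma$ under a morphism of
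Shimura data. It can also be tested after an embedding of Shimura data, since at
suitable levels an embedding gives a closed immersion. There are three basic
examples.
\begin{itemize}
\item[(i)] The stabilizer of $h$ in $G(\Q)$ acts near $s$. Its elements fix $s$
and act on the fibre of the local system by their $p$-components.
\item[(ii)] In the situation of \S3, $\Delta_s$ acts near $s$. Indeed $B$ is the
image under $\Theta_s$ of a polydisc in a local Shimura variety, and
$\delta^p\Theta_s=\Theta_s\delta_p$.
\item[(iii)] For the Siegel datum, the self-quasi-isogenies $\gamma$ of the
reduction of the polarized abelian variety act near $s$. For $\gamma_p$ close to
$1$, the Serre--Tate theorem says that $\gamma^p$ acts on the deformation space
as the automorphism $\gamma_p$ of the $p$-divisible group. That action is
continuous, also on the coverings given by level structures at $p$.
\end{itemize}

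\begin{lem}\label{A1}
Let $s=(T,h)$ be a special pair of a datum satisfying \eqref{Z}. Let
$H\supset T$ be a connected reductive subgroup whose adjoint group is
$\Q$-simple of type $A_1$, and suppose that $\pi$ is central in $H$. Let
$I_H\subset I_s$ be the corresponding inner form of $H$. Then the image of
$I_H^{\rm sc}(\Q)$ acts near $s$.
\end{lem}

\begin{proof}
If $H^{\ad}(\R)$ is compact, then $h$ is central in $H$. So $I_H=H$, and (i)
applies. Otherwise $(H,h)$ defines a Shimura datum. By [De1, 2.3.10] there is a
datum $H_1\subset\mathrm{GSp}$ with the same adjoint datum and simply connected
derived group. After conjugating by $H^{\ad}(\Q)$ we may assume that $h^{\ad}$
lifts to a point $h_1$ of it.

Let $H_2$ be the identity component of $H\times_{H^{\ad}}H_1$, with the special
point $(h,h_1)$ and its group $I_2$. The derived group of $I_2$ is
$I_H^{\rm sc}$. The map $H_2\to\mathrm{GSp}\times(H_2)_{\rm ab}$ is an embedding.
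Under it $I_H^{\rm sc}(\Q)$ acts trivially on the second factor. On the first it
acts by automorphisms of the polarized motive of degree one, that is, by
quasi-isogenies. By (iii) it acts near the special point of $H_2$, and hence
near $s$.
\end{proof}

\begin{lem}\label{trace}
Let a connected reductive $\Q$-group $I$ act faithfully on a motive. Let
$\Sigma'$ be a set of primes and $\delta\in\prod_{v\in\Sigma'}I(\Q_v)$. Suppose
that for all $\gamma$ in a Zariski dense subset of $I(\Q)$ the trace of
$\delta_v\gamma$ is a rational number independent of $v$. Then $\delta\in I(\Q)$.
\end{lem}

\begin{proof}
The $\Q$-algebra spanned by $I(\Q)$ is semisimple, so its trace form is
non-degenerate. It is already spanned by the given $\gamma$. The coordinates of
$\delta_v$ in a dual basis are therefore rational and independent of $v$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{aut}]
Write $\Delta=\Delta_s$, $I=I_s$ and $\Theta=\Theta_s$. Let $m\in X_p(k)$ be the
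base point and $K_J\subset J$ its stabilizer.

\emph{Step 1: $\Delta$ is a cocompact lattice in $I(\A_f)$.} The group
$K_J\times K^p$ acts freely on $Y_m$, so $\Delta$ is discrete. The element
$\pi\in\Delta$ is compact modulo the centre of $\GG$. For $\delta\in\Delta$ the
conjugates $\pi^N\delta\pi^{-N}$ tend to $\delta$ as $N$ becomes divisible, and
so they are eventually equal to $\delta$. Thus $\Delta\subset I(\A_f)$.

After replacing $\pi$ by a power we have $\pi^p\in K^p$, where $\pi^p$ is the
component away from $p$, and $\Phi^em=\pi_pm$ for some $e\neq0$. For
$g\in I(\A_f)$ put $x_g=\overline{g\Theta}(m)$. By Theorem \ref{frob},
$\Fr^ex_g=\pi^px_g$. So the $x_g$ have finitely many images in $S_K(k)$. The
image of $x_g$ determines the class of $g$ in
$(K_J\times K^p)\backslash\GG/\Delta$, and cocompactness follows.

We shall use repeatedly that a cocompact lattice in a split reductive
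$\ell$-adic group is Zariski dense.

\emph{Step 2: small elements of $\Delta$ are rational at finitely many places.}
The torus $T/Z$ is compact over $\R$, so it splits over a Galois CM field. Let
$F$ be the maximal real subfield. Put
\[
G'=\Res_{F/\Q}G^{\ad}_F,\qquad T'=\Res_{F/\Q}(T/Z)_F ,
\]
and let $s'$ be the image of $s$. Then $I'=I_{s'}$ is $\Res_{F/\Q}(I/Z)_F$.
Complex conjugation sends each root $\alpha$ to $-\alpha$. So the torus and the
root groups of $\pm\alpha$ generate a subgroup defined over $F$. Let
$H_\alpha\subset G'$ be its restriction of scalars. When $\alpha$ is a root of
$I$, Lemma \ref{A1} applies to $H_\alpha$. The group $I'$ is generated by $T'$
and the images of these $I^{\rm sc}_{H_\alpha}$.

Let $\Sigma$ contain a prime $\ell$ that splits $T$ and $F$. Choose a level and
a polydisc $B$ about $s'$. The elements of $T'(\Q)$ which are close to $1$
outside $\ell$ form a cocompact lattice in $T'(\Q_\ell)$. So some regular
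$t\in T'(\Q)$ gives a motion. The period of $s'$ is a non-degenerate fixed point
of $t_p$. By the implicit function theorem there is a compact open subgroup
$J_1$ such that every element of $J_1t_pJ_1$ has a classical fixed point in $B$.

Let $\Gamma$ be the group of those $\gamma\in I'(\Q)$ which give motions of $B$
and have $\gamma_p\in J_1$. By (i) and Lemma \ref{A1} it contains Zariski dense
subgroups of $T'$ and of the images of the $I^{\rm sc}_{H_\alpha}$. Hence it is
Zariski dense in $I'$. Let $\Delta_\Sigma$ be the group of those
$\delta\in\Delta$ whose image $\delta'$ gives a motion of $B$ with
$\delta'_p\in J_1$. By (ii) and Step 1, its projection to $I(\Q_\ell)$ is Zariski
dense.

For $\delta\in\Delta_\Sigma$ and $\gamma\in\Gamma$, the motion $(j,g)$ given by
$\delta't\gamma$ has a fixed point $z\in B$. As in Lemma \ref{special}, the
equation $gz=z$ yields an element of $G'(\Q)$. At $\Sigma$ this element is
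conjugate to $g$. At $p$ it is conjugate to the automorphism of the fibre at $z$
of the local system, whose de Rham realization is $j$. So the traces of
$\delta't\gamma$ in the adjoint representation, at the places of
$\Sigma\cup\{p\}$, are one and the same rational number. By Lemma \ref{trace},
the components of $\delta'$ at these places come from a single element of
$I'(\Q)$. That element lies in $(I/Z)(\Q)$.

\emph{Step 3: $\Delta\subset I(\Q)$.} By Lemmas \ref{fix} and \ref{special}(a),
an element of $\Delta$ with semisimple $p$-component has, in each
representation of $G$, a rational trace independent of the place. Let
$\delta\in\Delta$. The $\delta_1\in\Delta_\Sigma$ for which $(\delta\delta_1)_p$
is regular semisimple give a Zariski dense subset of $(I/Z)(\Q)$. By Lemma
\ref{trace} the image of $\delta$ in $I/Z$ is rational at $\Sigma\cup\{p\}$. As
$\Sigma$ is arbitrary, this image lies in $(I/Z)(\Q)$.

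It follows that commutators of elements of $\Delta$ lie in $I(\Q)$. So does
$T(\Q)$, and hence $\Delta\cap I(\Q)$ is Zariski dense in $I$. We repeat the last
argument with this subgroup and a faithful representation of $G$, and obtain
$\Delta\subset I(\Q)$.

\emph{Step 4: equality.} By Step 1, $\Delta$ has finite index in $I(\Q)$. Since
$I$ is anisotropic modulo its centre, each element of $I(\Q)$ lies in a maximal
$\Q$-torus $T_1$. Choose $\delta\in T_1(\Q)\cap\Delta$ which is strongly regular
in $G$. Lemmas \ref{fix} and \ref{special}(b) give a torus $T_2$ with
$T_2(\A_f)=T_1(\A_f)$ in $\GG$ and $T_2(\Q)\subset\Delta$. By Step 3,
$T_2(\Q)\subset T_1(\Q)$. As $T_2(\Q)$ is Zariski dense, the identification of
the two tori is defined over $\Q$. So $T_1(\Q)=T_2(\Q)\subset\Delta$.
\end{proof}

\section{Proof of the conjecture}

Consider pairs $(D,\Delta)$ formed by an isocrystal and a subgroup
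$\Delta\subset\GG$. The set $\Delta\backslash X_p(k)\times G(\A_f^p)$, with the
actions of $\Phi$ and $G(\A_f^p)$, depends only on the isomorphism class of the
pair. An isogeny class gives such a pair. So does an admissible $\phi$, once a
point of $X^p(\phi)$ is chosen. By \eqref{dec} and Theorem \ref{frob}, it
suffices to find a bijection between isogeny classes and classes of admissible
homomorphisms under which the pairs are isomorphic.

We form a bipartite graph. Its vertices on one side are the isogeny classes, and
on the other the classes of admissible homomorphisms. Its edges are the
$G(\Q)$-conjugacy classes of special pairs, the edge $s$ joining $\Theta_s$ to
$\phi_s$. By Theorem \ref{aut} the two ends of an edge give isomorphic pairs.
We must therefore find a perfect matching.

We use the following theorem on gerbes. Let $\phi$ be admissible, $T\subset
I_\phi$ a maximal torus, and $\mu_T$ an adapted cocharacter of $T$. Then some
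$g\in G(\overline\Q)$ carries $\phi$ to $\phi_s$ for a special pair $s=(T_1,h)$,
and carries $(T,\mu_T)$ isomorphically, over $\Q$, to $(T_1,\mu_h)$. For simply
connected $G_{\rm der}$ this is shown in the proofs of [LR, Thm.~5.3 and Lemma
5.23]. The general case is in [Ki, \S3.5] and [KSZ, \S3.3]. Together with Lemma
\ref{fix} and Theorem \ref{unif}, it shows that every vertex lies on an edge.

The pair of any vertex thus has the form $(D,I(\Q))$. The subgroup $I(\Q)$
determines the $\Q$-group $I$, being Zariski dense in it. A \emph{marking} of
the pair is a maximal $\Q$-torus of $I$ together with an adapted cocharacter.

\begin{lem}\label{edges}
At each vertex, $(T,h)\mapsto(T,\mu_h)$ is a bijection from the edges at the
vertex to the $I(\Q)$-conjugacy classes of markings.
\end{lem}

\begin{proof}
Consider first a vertex $\Theta$. A marking $(T,\mu_T)$ defines a point
$\xi\in\Fl^a$ fixed by $T$. Apply Lemma \ref{special}(b) to the germ of $\Theta$
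at $\xi$ and to a strongly regular element of $T(\Q)$. We obtain a special pair
with torus $T$ and period $\xi$. The cocharacters $\mu_h$ and $\mu_T$ of $T$
define the same filtration, so they are equal. This proves surjectivity.

If $s$ and $s'$ give conjugate markings, there is an isomorphism $(j,g^p)$
carrying $(\Theta_s,T,\xi_s)$ to $(\Theta_{s'},T',\xi_{s'})$. Then
$[h',1]=(g_p,g^p)[h,1]$ for some $g_p\in G(\Q_p)$. So $(g_p,g^p)$ lies in
$G(\Q)$, and it conjugates $s$ to $s'$.

At a vertex $\phi$, surjectivity is the theorem just quoted. Suppose that
$g\in G(\overline\Q)$ carries $(\phi_s,T,\mu_h)$ to $(\phi_{s'},T',\mu_{h'})$.
The induced map $T\to T'$ is defined over $\Q$. By the functoriality of
$\psi_{T,\mu}$, the cocycle $\rho\mapsto g\rho(g)^{-1}$ is a coboundary in $T'$.
After multiplication by an element of $T'(\overline\Q)$, the element $g$ is
therefore rational, and it conjugates $s$ to $s'$.
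\end{proof}

Define the \emph{colour} of an edge $s=(T,h)$ to be the isomorphism class of the
system consisting of $D_s$, the $\Q$-torus $T$, the cocharacter $\mu_h$ and the
embedding $T(\A_f)\subset\GG$. There are only finitely many edges of each
colour. Indeed the colour fixes the $G(\A_f^p)$-conjugacy class of the embedding
$T\to G$, the cocharacter determines $h$, and the kernel of
$H^1(\Q,T)\to\prod_{\ell\ne p}H^1(\Q_\ell,T)$ is finite.

The colour of an edge can be read off from its marking. By Lemma \ref{edges},
the number of edges of a given colour at a vertex depends only on the pair
$(D,I(\Q))$. It is thus the same at both ends of every edge, and so it is
constant on each connected component of the graph.

On each component choose a colour that occurs there, and keep only the edges of
that colour. What remains is a finite regular bipartite graph of positive
degree which contains all the vertices of the component. By K\"onig's theorem it
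has a perfect matching. The union of these matchings is the required bijection,
and Theorem \ref{main} is proved. \qed

\end{document}
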